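# The additivity principle for nonlinear energy exchange models

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study versions of the Kipnis Marchioro Presutti (KMP) model in which two neighbors with energies $\zeta_x,\zeta_y$ redistribute them, by a reversible rule, at a rate of order $(\zeta_x+\zeta_y)^m$, $m>0$. The class contains the non-gradient models that Gaspard and Gilbert obtained from colliding hard disks and hard spheres. The system fills a $d$-dimensional slab of side $N$ between two heat reservoirs. We prove a large deviation principle for the heat taken from a reservoir in time $t$, as $t\to\infty$ and then $N\to\infty$. The rate function is the one predicted by the additivity principle of Bodineau and Derrida, with the Green–Kubo conductivity. This holds in every dimension, for all boundary temperatures and all currents. Conditioned on the current, the system is in local equilibrium around the optimal temperature profile. The proof reverses time on one side of a hyperplane and estimates the entropy that crosses it.

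## 1 Introduction

A conductor placed between two reservoirs at different temperatures settles in a state that carries heat and is not described by a Gibbs measure. One would like to compute the fluctuations of this state from a few transport coefficients, as the equilibrium fluctuations are computed from the free energy.

Much of what is known comes from models with a special algebraic structure. In the KMP model [18] neighboring oscillators share their energy uniformly, at constant rate. De Masi, Ferrari and Gabrielli [7] showed that its stationary state is a mixture of products of exponential laws, whose means are hidden temperatures performing a random averaging process; see [11] for extensions. This representation, like duality, uses that the clocks do not depend on the energies.

In a mechanical system faster particles collide more often. Gaspard and Gilbert [9, 10] considered hard disks and spheres confined in the cells of a lattice. In a limit of rare collisions they arrived at an energy exchange process with rates of order $\sqrt{\zeta_x+\zeta_y}$. It belongs to the class of models of mechanical form of [12]. Sasada proved the spectral gap estimate for it [21] and showed that it is not of gradient type [22]. No dual process is known.

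We recall the prediction for such a system. Suppose that the rates are homogeneous of degree $m$, so that the conductivity at temperature $T$ is $\kappa T^m$. Let $W_t$ be the heat that a slab of side $N$ takes from its left reservoir up to time $t$. The additivity principle of Bodineau and Derrida [5] asserts that
$$\mathbb P\big(W_t\approx j\,tN^{d-2}\big)\simeq e^{-tN^{d-2}I(j)},\tag{1.1}$$
$$I(j)=\inf_{\Theta}\int_0^1\frac{\big(j+\kappa\,\Theta(r)^m\,\Theta'(r)\big)^2}{4\kappa\,\Theta(r)^{m+2}}\,dr .\tag{1.2}$$
The infimum is over positive $\Theta\in H^1(0,1)$ whose boundary values are the reservoir temperatures $T_0,T_1$.

Formula (1.2) assumes that the cheapest way to carry an atypical current is a profile constant in time. This can fail, and on a ring travelling waves may be cheaper [1, 6]. The sufficient condition given in [1] is a concavity property of the mobility. It is violated by the models considered here and by the KMP model, for which the principle was tested numerically in [15].

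There are microscopic obstacles too. Large deviations of a non-gradient system were studied in [20], its stationary state in [17], and the order of limits in (1.1), for an exclusion process, in [3]. Those arguments rely on bounded variables or strong integrability. Here the current grows like the power $m+1$ of the energy and its variance like the power $m+2$, while the equilibrium measures have only exponential tails. The difficulty is already present in the KMP model [4]. For that model in $d\ge2$, Heydecker [13] found trajectories of finite cost that macroscopic fluctuation theory does not describe.

In this paper we prove (1.1)–(1.2) for every $m>0$ and every dimension, for a class of exchange rules containing both Gaspard–Gilbert models. This is Theorem 2.1, our main result. Theorem 2.2 identifies the state of the system conditioned on the current.

We never estimate the energy current in the bulk. We use instead the entropy current, which at temperature $T$ is the energy current divided by $T$. It is controlled by the moment of order $m$ alone (Lemma 5.2), and this moment is controlled by the cost of the fluctuation. The entropy current enters through a local form of the Gallavotti–Cohen symmetry [19]: reversing time to the left of a hyperplane changes the cost by the entropy that crosses the boundary of that region (Lemma 5.3). Choosing the hyperplane at random, with a suitable law, gives exactly (1.2).

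Entropy balances for marginals go back to Holley and Stroock [14]. The idea of replacing the local energy balance by an entropy inequality and the total energy balance comes from the theory of compressible fluids [8].

## 2 Definitions and results

Fix $d\ge1$ and $T_0,T_1>0$. The vertex set is $\overline{\mathbb V}=\{0,\dots,N\}\times(\mathbb Z/N\mathbb Z)^{d-1}$, and layer $n$ consists of the vertices with first coordinate $n$. Layers $0$ and $N$ are the boundary. The other vertices are internal and form the set $\mathbb V$. The edges are the pairs $(x,x+e_i)$ with at least one internal end. We write $x_n=(n,0,\dots,0)$, and $\tau_x$ for the translation of a function by $x$.

A configuration assigns an energy $\zeta_x>0$ to each vertex. For an edge $b=(x,y)$ put $s_b=\zeta_x+\zeta_y$ and $u=\zeta_x/s_b$. Let $K_b(\zeta,d\zeta')$ be the kernel that replaces $(\zeta_x,\zeta_y)$ by $(vs_b,(1-v)s_b)$ at rate
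$$s_b^m\,k(u,v)\,dv,\qquad v\in(0,1).$$
Here $m>0$. We assume that there are $\alpha,c_0>0$ and $q>1$ such that, with $\mathsf B$ the Beta$(\alpha,\alpha)$ density,
$$\begin{gathered}k(u,v)=k(1-u,1-v),\qquad \mathsf B(u)k(u,v)=\mathsf B(v)k(v,u),\\ k(u,v)\ge c_0\mathsf B(v),\qquad \sup_u\int_0^1k(u,v)^q\,dv<\infty .\end{gathered}\tag{2.1}$$
Let $\lambda=\prod_x\zeta_x^{\alpha-1}d\zeta_x$. By the second condition the measure $\lambda(d\zeta)K_b(\zeta,d\zeta')$ is symmetric. The equilibrium measure $\nu_T$ is the product of Gamma laws with shape $\alpha$ and scale $T$, and $\nu=\nu_1$. We write $\nabla g=g(\zeta')-g(\zeta)$, or $\nabla_bg$ to specify the edge.

**Examples.** The choice $k=1$, $\alpha=1$ is the KMP model with clocks of rate $s_b^m$. The Gaspard–Gilbert models have $m=\frac12$. Let $r_1\le r_2$ be the two numbers $u\wedge v$ and $(1-u)\wedge(1-v)$. Up to constant factors, their kernels are [22]
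$$k=\int_0^{\pi/2}\frac{d\theta}{\sqrt{r_2-r_1\sin^2\theta}}\quad(\text{disks},\ \alpha=1),\qquad k=\sqrt{\frac{r_1}{u(1-u)}}\quad(\text{spheres},\ \alpha=\tfrac32).$$
The first lies between $\frac\pi2$ and $\frac\pi2|u+v-1|^{-1/2}$. The second lies between $\sqrt{v(1-v)}$ and $\sqrt2$. Both satisfy (2.1).

Let $\nu_\partial$ be the law of independent boundary energies, distributed as $\nu_{T_0}$ in layer $0$ and as $\nu_{T_1}$ in layer $N$. The process $\zeta(t)\in(0,\infty)^{\mathbb V}$ has generator
$$Lg=\sum_b\int\nu_\partial(d\zeta_\partial)\int K_b(\zeta,d\zeta')\,\nabla g .$$
Thus the boundary energies are sampled afresh at each jump. We record them as part of the trajectory. The initial law $\pi$ is any law that has a bounded density, has compact support in $(0,\infty)^{\mathbb V}$, and is invariant under the translations of the torus. Let $W_t$ be the net energy lost by layer $0$ in the jumps up to time $t$, and put $\mathcal J_t=W_t/(tN^{d-2})$.

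The conductivity is given by the variational form of the Green–Kubo formula, in equilibrium on $\mathbb Z^d$:
$$\kappa=\frac12\inf_G\sum_{i=1}^d\int\nu(d\xi)K_{(0,e_i)}(\xi,d\xi')\Big(\mathbf 1_{\{i=1\}}(\xi_0-\xi_0')+\sum_{y}\nabla\tau_yG\Big)^2 .\tag{2.2}$$
The infimum is over bounded local functions. We check in Section 4 that $\kappa>0$.

**Theorem 2.1** (Additivity principle). *Assume (2.1) and define $I$ by (1.2) and (2.2). For every closed $S\subset\mathbb R$ and every open $O\subset\mathbb R$,*
$$\limsup_{N\to\infty}\limsup_{t\to\infty}\frac{\log\mathbb P(\mathcal J_t\in S)}{tN^{d-2}}\le-\inf_SI,\qquad \liminf_{N\to\infty}\liminf_{t\to\infty}\frac{\log\mathbb P(\mathcal J_t\in O)}{tN^{d-2}}\ge-\inf_OI .$$

**Theorem 2.2** (The conditioned state). *For every $j$ the infimum (1.2) has a unique minimizer $\Theta_j$. For $r\in(0,1)$ and every bounded continuous local function $f$,*
$$\lim_{\delta\to0}\limsup_{N\to\infty}\limsup_{t\to\infty}\Big|\,\mathbb E\Big[\frac1t\int_0^t\tau_{x_{\lfloor rN\rfloor}}f(\zeta(s))\,ds\ \Big|\ |\mathcal J_t-j|<\delta\Big]-\nu_{\Theta_j(r)}(f)\Big|=0 .$$

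By Lemma 5.1, $I$ is continuous, diverges at infinity, and vanishes only at $j_*=\kappa(T_0^{m+1}-T_1^{m+1})/(m+1)$. At this one value of $j$ the two theorems reduce to Fourier's law and local equilibrium.

The proofs use the description of a long trajectory by an occupation measure and a flow, as in [2]. For finite measures put
$$H(Q|F)=\sup_{\varphi\text{ bounded}}\big\{Q(\varphi)-F(e^\varphi-1)\big\}=Q\Big(\log\frac{dQ}{dF}\Big)-Q(1)+F(1).\tag{2.3}$$

**Definition 2.3.** A *pair* consists of a probability $\mu=\bar\mu\otimes\nu_\partial$, with a density $p$ with respect to $\lambda$, and of finite measures $Q_b(d\zeta,d\zeta')$, one for each edge. We set $F_b=\mu(d\zeta)K_b(\zeta,d\zeta')$ and require $\mu(s_b^m)$, $Q_b(s_b)$ and $H(Q_b|F_b)$ to be finite.

The pair is *balanced, with current $j$ and defect $\varrho\ge0$*, if it is invariant under the translations of the torus and the following hold.

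1. $|\sum_bQ_b(\nabla g)|\le N^{-2}\|g\|_\infty$ for every bounded function $g$ of the internal energies.
2. $\sum_bQ_b((\nabla g)_-)\le\sum_bQ_b((\nabla g)_+)+\varrho$ whenever $g$ is the logarithm of the $\lambda$-density of a marginal of $\bar\mu$.
3. $J_0\ge j/N-N^{-2}$ and $J_1\ge-j/N-N^{-2}$. Here $J_0$ and $J_1$ are the values of $Q_b(\zeta_x-\zeta_x')$ for $x=x_0$ and $x=x_N$, with $b$ the edge at $x$.

Its *cost* is $\mathcal C=N^{1-d}\big(\varrho+\sum_bH(Q_b|F_b)\big)$.

**Proposition 2.4.** *Consider balanced pairs with currents $j_N$, along a sequence $N\to\infty$ on which $N\mathcal C$ is bounded.*

*(a) The sequence $j_N$ is bounded.*

*(b) If $j_N\to j$, then $\liminf N\mathcal C\ge I(j)$.*

*(c) Suppose also that $N\mathcal C\to I(j)$, and let $\Theta$ be any minimizer in (1.2). Then $\mu(\tau_{x_{\lfloor rN\rfloor}}f)\to\nu_{\Theta(r)}(f)$ for $r$ and $f$ as in Theorem 2.2.*

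**Proposition 2.5.** *Let $j\in\mathbb R$ and $\varepsilon>0$. For all large $N$ there is a pair with $p>0$ and $dQ_b/dF_b>0$ such that:*

- *$\sum_bQ_b(\nabla g)=0$ for every bounded function $g$ of the internal energies;*
- *$\sum_bQ_b(\nabla g)=-jN^{d-2}$ when $g$ is the total energy of layer $0$;*
- *$\sum_bH(Q_b|F_b)\le(I(j)+\varepsilon)N^{d-2}$.*

In Section 3 we deduce the theorems from these propositions. Section 4 contains the equilibrium estimates. We prove Proposition 2.4 in Section 5 and Proposition 2.5 in Section 6.

## 3 Proofs

### 3.1 Conditioned trajectories

In this subsection $N$ is fixed and constants may depend on it. Let $|\zeta|$ be the total internal energy. It changes only at boundary edges. By the symmetry of $k$ the change can be written $\eta-vs_b$, where $\eta$ is the sampled boundary energy. Let $q'$ be conjugate to $q$. For $c>0$, Hölder's inequality gives
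$$\int_0^1k(u,v)\big(e^{c(\eta-vs_b)}-1\big)dv\le Ce^{c\eta}\min\{1,(cs_b)^{-1/q'}\}-c_0 .$$
This is negative unless $s_b\le C'e^{cq'\eta}$. Its product with $s_b^m$ is therefore at most $C''e^{c(1+mq')\eta}$, which is integrable in $\eta$ for small $c$. Hence $Le^{c|\zeta|}\le Ce^{c|\zeta|}$. So the process does not explode, and
$$\mathbb E\,e^{c|\zeta(t)|}\le Ce^{Ct}.\tag{3.1}$$
Since $\lambda K_b$ is symmetric, the law of $\zeta(t)$ has a density.

**Lemma 3.1.** *Fix $N$ and $K$. Let $t$ be large enough and put $t'=t+t^{-m}$. If an event $A=\{\mathcal J_t\in S\}$ has probability at least $e^{-KtN^{d-2}}$, then there is a balanced pair with current $(t/t')\,\mathbb E[\mathcal J_t|A]$ and $N\mathcal C\le K+1/N$. Its measure $\bar\mu$ is within $1/t$, in total variation, of the time average of the laws of $\zeta(s)$, $s\le t$, given $A$.*

*Proof.* Let $\pi_s$ be the law of $\zeta(s)$ given $A$, and set
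$$\bar\mu=\frac1{t'}\Big(\int_0^t\pi_s\,ds+t^{-m}\pi_t\Big).$$
Let $t'Q_b$ be the conditional expectation, given $A$, of the counting measure of the jumps $(\zeta,\zeta')$ made at $b$ up to time $t$. By (3.1) all polynomial moments of $\mu$ and $Q_b$ are finite. Also $\pi_t(e^{c|\zeta|})\le Ce^{Ct}$, so $\pi_t(|\zeta|^a)\le C_at^a$ for every $a>0$.

For bounded $\varphi_b$, the exponential of
$$\sum_{\text{jumps}}\varphi_b(\zeta,\zeta')-\sum_b\int_0^tds\int\nu_\partial\int K_b\,(e^{\varphi_b}-1)$$
has expectation at most one, given $\zeta(0)$. The conditioned law has relative entropy $-\log\mathbb P(A)$. Use the chain rule and the entropy inequality, and optimize over the $\varphi_b$. This gives
$$H(\pi_0|\pi)+t'\sum_bH(Q_b|F_b)\le-\log\mathbb P(A)+C.\tag{3.2}$$
The constant accounts for the term $t^{-m}\pi_t$, which adds a bounded mass to $t'F_b$.

For bounded internal $g$ we have
$$t'\sum_bQ_b(\nabla g)=\pi_t(g)-\pi_0(g).\tag{3.3}$$
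This gives condition 1. Applied to $|\zeta|$, by truncation, it gives $J_0+J_1\ge-C/t$. So condition 3 holds with $j=NJ_0=(t/t')\mathbb E[\mathcal J_t|A]$.

Now let $g=\log\bar p$, where $\bar p$ is the density of a marginal of $\bar\mu$. Since $\pi(\bar p)\le C$, the entropy inequality gives $\pi_0(g_+)\le H(\pi_0|\pi)+C$. Let $\Sigma$ be the total energy of the vertices of the marginal, and fix $a$ so large that $(1+\Sigma)^{-a}$ is $\lambda$-integrable. Since $\pi_t\le t't^m\bar\mu$, Jensen's inequality gives
$$\pi_t(g_-)\le\pi_t\Big(\log\Big(1+\frac{(1+\Sigma)^{-a}}{\bar p}\Big)\Big)+a\,\pi_t(\log(1+\Sigma))\le C\log t .$$
Apply (3.3) to the truncations of $g$ and use monotone convergence. Condition 2 follows with $t'\varrho=H(\pi_0|\pi)+C\log t$, and (3.2) bounds the cost. ∎

### 3.2 Proof of Theorem 2.1

*Upper bound.* Suppose that, for infinitely many $N$, there are arbitrarily large $t$ with $\mathbb P(\mathcal J_t\in S)\ge e^{-KtN^{d-2}}$. Divide $[-N,N]$ into intervals of length $1/N$, and add the two remaining half-lines. For suitable large $t$, the intersection of $S$ with one of these sets satisfies the same bound with $K+1/N$ in place of $K$.

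Lemma 3.1 gives balanced pairs with $N\mathcal C\le K+2/N$. By Proposition 2.4(a) their currents are bounded, so the chosen set is eventually not a half-line. The currents then have a limit point $j\in S$, and $K\ge I(j)$ by Proposition 2.4(b).

*Lower bound.* Take $j\in O$ and the pair of Proposition 2.5. Let $\mathbb P'$ be the law of the process whose jump intensities are multiplied by $dQ_b/dF_b$. The measure $\sum_bQ_b$ is finite and its two internal marginals coincide. Hence the jump chain has a finite invariant measure, and the process started from $\bar\mu$ is stationary and does not explode.

This process is ergodic. Indeed an invariant function has $\nabla_bg=0$ almost everywhere, for each $b$. The internal edges force it to depend only on $|\zeta|$, by (4.1) below, and then a boundary edge forces it to be constant. By the ergodic theorem, $\mathbb P'$-almost surely,
$$\mathcal J_t\to j,\qquad\frac1t\log\frac{d\mathbb P'}{d\mathbb P}\Big|_{[0,t]}\to\sum_bH(Q_b|F_b).$$
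These limits also hold when both processes start from $\pi$, because $\pi\ll\bar\mu$. Changing measure, we obtain $\liminf_tt^{-1}\log\mathbb P(\mathcal J_t\in O)\ge-(I(j)+\varepsilon)N^{d-2}$. ∎

### 3.3 Proof of Theorem 2.2

Let $\Theta$ be a minimizer, which exists by Lemma 5.1. If the limit fails for $\Theta$, the difference stays away from zero along a sequence with $\delta\to0$, $N\to\infty$, and $t$ as large as we wish for each $N$. By the lower bound we can choose the sequence so that the conditioning event has probability at least $\exp\{-(I(j)+o(1))tN^{d-2}\}$.

Lemma 3.1 then gives balanced pairs with $j_N\to j$ and $\limsup N\mathcal C\le I(j)$. This contradicts Proposition 2.4(b),(c). Since the limit holds for every minimizer, there is only one. ∎

## 4 Closed forms

In this section we work on $\mathbb Z^d$ with the measure $\nu$. Put $\Lambda_\ell=\{-\ell,\dots,\ell\}^d$ and $\Sigma_\Lambda=\sum_{x\in\Lambda}\xi_x$. A function has *degree* $z$ if it is multiplied by $c^z$ when all energies are multiplied by $c$. A function of $\xi_\Lambda$ of degree zero is independent of $\Sigma_\Lambda$.

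**Background.** Lemma 4.2 is the analogue for our model of Varadhan's characterization of closed forms [23], [16, Appendix 3]. We follow his scheme, and include the proof because the rates are unbounded and degenerate.

The one result that we import is Sasada's spectral gap estimate [21, Theorem 1 for $d=1$ and Remark 1.1 for $d\ge2$]. For a cube $\Lambda$ of side $\ell$ and a function $G$ of $\xi_\Lambda$,
$$\Big(\frac{\Sigma_\Lambda}{|\Lambda|}\Big)^m\operatorname{Var}_\nu(G\,|\,\Sigma_\Lambda)\le C\ell^2\sum_{b\subset\Lambda}\nu\Big(\int K_b\,(\nabla G)^2\,\Big|\,\Sigma_\Lambda\Big).\tag{4.1}$$
We use her result for $k(u,v)=\mathsf B(v)$; the lower bound in (2.1) gives it for our $k$. Applying the one dimensional estimate along a path through all the vertices, we also get (4.1) for any box, with a constant depending on the box.

**Forms.** For an antisymmetric function $\phi(\xi,\xi')$ of the configurations before and after an exchange at $b$, put $\|\phi\|^2=\frac12\int\nu K_b\,\phi^2$. A *form* is a $d$-tuple of such functions, one for each edge $(0,e_i)$. The forms of finite norm make up a Hilbert space $\mathcal H$.

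If $\phi$ lives on $(y,y+e_i)$, then $[\phi]$ is its translate to $(0,e_i)$, seen as a form with one nonzero component. Define
$$E_i=[\nabla_{(0,e_i)}\xi_{e_i}],\qquad dG=\sum_b[\nabla_bG].$$
Let $\mathcal H_0$ be the closure of $\{dG: G\text{ bounded and local}\}$, and let $\omega_*$ be the projection of $E_1$ on $\mathcal H_0^\perp$. Then (2.2) says that $\kappa=\|\omega_*\|^2$.

For $i\ge2$, the reflection of the $i$-th axis induces an isometry of $\mathcal H$, by the symmetry of $k$. It preserves $\mathcal H_0$ and $E_1$, and changes the sign of $E_i$. Hence $\omega_*\perp E_i$.

Given a function $f$ of one energy, put $\bar f=f(\xi_{e_1})-f(\xi_0)$. On the edge $b=(0,e_1)$ define
$$\psi_f=\frac{\mathsf B(v)}{s_b^mk(u,v)}\,\nabla\bar f .$$
It is antisymmetric, and $\int K_b\,\psi_f=-\bar f$. We use it for $f(\xi)=\xi^z$ with $\operatorname{Re}z=m$, when it is bounded, and for bounded $f$ vanishing near zero. In both cases $\psi_f\in\mathcal H$; scalar products are extended bilinearly to complex forms.

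We have $\langle[\nabla_bG],\psi_f\rangle=\nu(G\bar f)$. The sum of this expression over the translates of $G$ telescopes. Therefore
$$\psi_f\perp\mathcal H_0,\qquad\langle\omega_*,\psi_f\rangle=\langle E_1,\psi_f\rangle=\operatorname{Cov}_\nu(f(\xi_0),\xi_0).\tag{4.2}$$
For $f=\xi^z$ the covariance is $z\,\nu(\xi_0^z)\ne0$. In particular $\kappa>0$.

A *test form* is a bounded local form of degree zero.

**Lemma 4.1.** *Test forms are dense in $\mathcal H$. The forms $dG$, with $G$ bounded, local and of degree zero, are dense in $\mathcal H_0$.*

*Proof.* Put $\hat T=\Sigma_{\Lambda_\ell}/(\alpha|\Lambda_\ell|)$, which tends to $1$ almost surely. A bounded continuous local form $\phi$ is the limit of the test forms $\phi(\xi/\hat T,\xi'/\hat T)$.

For $G$ depending on a fixed $\Lambda$ we have $\|dG\|^2\le C\nu((1+\Sigma_\Lambda)^mG^2)$. So it suffices to approximate $dG$ for $G\in C_c^\infty((0,\infty)^\Lambda)$, and we use $G(\xi/\hat T)$. The gradients on the edges meeting $\Lambda$ converge by dominated convergence. The only other contributions come from the $O(\ell^{d-1})$ edges leaving $\Lambda_\ell$. Each of them has norm $O(\ell^{-d})$, because $G(\xi/\hat T)$ is Lipschitz in $\log\hat T$. ∎

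Call $\omega\in\mathcal H$ *closed* if it is a weak limit, along a sequence $\ell\to\infty$, of
$$\frac1{|\Lambda_\ell|}\sum_{b\subset\Lambda_\ell}[\nabla_bG_\ell],\qquad\text{where}\quad\sum_{b\subset\Lambda_\ell}\|\nabla_bG_\ell\|^2\le C\ell^d\tag{4.3}$$
and $G_\ell\in L^2(\nu)$ depends on $\xi_{\Lambda_\ell}$.

**Lemma 4.2.** *A closed form $\omega$ belongs to $\mathcal H_0+\operatorname{span}(E_1,\dots,E_d)$. Consequently*
$$\kappa\,\langle\omega,\psi_f\rangle=\operatorname{Cov}_\nu(f(\xi_0),\xi_0)\,\langle\omega,\omega_*\rangle .\tag{4.4}$$

*Proof.* Both sides of (4.4) vanish on $\mathcal H_0$ and on $E_2,\dots,E_d$, and they agree on $E_1$. So it suffices to prove the first assertion.

*Step 1: an inequality on a segment.* Fix an integer $n\ge2$ with $n\alpha>m$. Let $Z(\xi_0,\dots,\xi_n)$ have mean zero. Put $A=\nu(Z|\xi_0)$, $B=Z-A$ and $\mathcal D=\sum_{i<n}\|\nabla_{(i,i+1)}Z\|^2$. We claim that
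$$\nu\big((1+\xi_0^m)A^2\big)\le C\big(\nu(B^2)+\mathcal D\big).\tag{4.5}$$
Let $\Sigma=\xi_0+\dots+\xi_n$ and $\bar Z=\nu(Z|\Sigma)$. By (4.1), $\nu(\Sigma^m(Z-\bar Z)^2)\le C\mathcal D$. Write $A=\bar Z+(Z-\bar Z)-B$ and exchange $\xi_0$ with $\xi_1$, which leaves $\bar Z$ unchanged. This gives
$$2\nu(\xi_2\ge1)\,\nu(A^2)=\nu\big(\mathbf 1_{\{\xi_2\ge1\}}(A(\xi_0)-A(\xi_1))^2\big)\le C(\nu(B^2)+\mathcal D).$$

For the weighted part write $A=\nu(Z-\bar Z|\xi_0)+\nu(\bar Z|\xi_0)$. The first term contributes at most $C\mathcal D$. With $Y=\Sigma-\xi_0$, the Cauchy–Schwarz inequality gives
$$\nu\big(\xi_0^m\,\nu(\bar Z|\xi_0)^2\big)\le\nu(e^{Y/2})\,\nu\big(\xi_0^me^{-Y/2}\bar Z^2\big)\le C\nu\big((\Sigma/Y)^m\bar Z^2\big)\le C\nu(Z^2).$$
The last step holds because $Y/\Sigma$ is Beta$(n\alpha,\alpha)$ and independent of $\Sigma$. Since $\nu(Z^2)=\nu(A^2)+\nu(B^2)$, (4.5) follows.

*Step 2: the bulk.* Replace $G_\ell$ by
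$$G=\big(G_\ell-\nu(G_\ell|\Sigma_{\Lambda_\ell})\big)\,\mathbf 1\{\Sigma_{\Lambda_\ell}\ge\alpha|\Lambda_\ell|/2\}.$$
The gradients in (4.3) are multiplied by the indicator. Testing against bounded forms shows that the weak limit is unchanged. By (4.1), $\nu(G^2)\le C\ell^{d+2}$.

Write $G_U=\nu(G|\xi_U)$. For $b\subset U$, $\nabla_bG_U$ is a conditional expectation of $\nabla_bG$, so its norm is no larger. Fix $\delta>0$. By orthogonality of martingale increments there is $\ell'\in[(1-\delta)\ell,\ell-n]$ with
$$\nu\big((G_{\Lambda_{\ell'+n}}-G_{\Lambda_{\ell'}})^2\big)\le C_\delta\,\ell^{d+1}.\tag{4.6}$$

Take $U=\Lambda_{\ell'}$. Split $|\Lambda_\ell|^{-1}dG_U$ into the part coming from edges inside $U$ and the parts coming from the $2d$ faces. Tested against a local form, $[\nabla_bG_U]$ and $[\nabla_bG]$ agree for all but $O(\ell^{d-1})$ edges $b\subset U$. Moreover $O(\delta\ell^d)$ edges of $\Lambda_\ell$ are not inside $U$. So every weak limit point of the first part is within $C\sqrt\delta$ of $\omega$.

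*Step 3: a face.* Consider the face with outer normal $e$. For $x$ in it put
$$A_x=G_U-G_{U\setminus\{x\}},\qquad B_x=G_{U\cup\{x+e,\dots,x+ne\}}-G_U,\qquad B_x'=G_{U\cup\{x+e\}}-G_U .$$
The $B_x$ are projections of the increment in (4.6) on mutually orthogonal subspaces. Thus $\sum_x\nu(B_x'^2)\le\sum_x\nu(B_x^2)\le C\ell^{d+1}$. Apply (4.5) to $A_x+B_x$, conditionally on $\xi_{U\setminus\{x\}}$. We get $\sum_x\nu((1+\xi_x^m)A_x^2)\le C\ell^{d+1}$. Hence
$$A^\ell=|\Lambda_\ell|^{-1}\sum_x\tau_{-x}A_x,\qquad B^\ell=|\Lambda_\ell|^{-1}\sum_x\tau_{-x}B'_x$$
are bounded in $L^2((1+\xi_0^m)\nu)$ and $L^2(\nu)$ respectively. Let $A,B$ be weak limits along a subsequence. The function $A$ depends on the half-space $\mathbb H=\{y\cdot e\le0\}$, and $B$ depends on $\mathbb H\cup\{e\}$.

Fix an edge $b\subset\mathbb H$. At most $O(\ell^{d-2})$ vertices $x$ of the face have $x+b\not\subset U$, and they contribute $O(\ell^{-1/2})$ in norm to $A^\ell$ and $B^\ell$. After removing them,
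$$\|\nabla_bB^\ell\|\le2|\Lambda_\ell|^{-1}\sum_x\|\nabla_{x+b}G\|=O(\ell^{-1/2}).$$
So $\nabla_bB=0$. In the same way $\nabla_bA=0$ for $b\subset\mathbb H\setminus\{0\}$, and $\nabla_{(0,e)}(A+B)=0$.

By the Hewitt–Savage law, $A=A(\xi_0)$ and $B=B(\xi_e)$. Their sum is a function of $\xi_0+\xi_e$. Differentiating in the sense of distributions, we see that $A$ is affine. The contribution of the face is $[\nabla_{(0,e)}A^\ell]$, and it therefore converges weakly to a multiple of some $E_i$.

All gradients of $G_U$ have finite norm, so $dG_U\in\mathcal H_0$ by truncation. We conclude that $\omega$ is within $C\sqrt\delta$ of the closed subspace $\mathcal H_0+\operatorname{span}(E_i)$. Let $\delta\to0$. ∎

## 5 Partial time reversal

### 5.1 The optimal profile

Put $\beta=1/\Theta$, $\beta_0=1/T_0$, $\beta_1=1/T_1$ and $\chi=\kappa\beta^{-m-2}$. The integral in (1.2) equals
$$\frac14\int_0^1\Big(\frac{j^2}\chi+\chi\beta'^2\Big)dr-\frac j2(\beta_1-\beta_0).\tag{5.1}$$
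In the next lemma, $w(r)$ will be the probability that time is reversed at the point $r$.

**Lemma 5.1.** *The infimum (1.2) is attained and its minimizers are smooth. The function $I$ is continuous, diverges at infinity and vanishes only at $j_*$.*

*Let $j\ge0$ and let $\Theta$ be a minimizer. There are smooth functions $a,a^*$ and a smooth nonincreasing $w:[0,1]\to(0,1)$ such that, with $\bar a=(1-w)a+wa^*$,*
$$(1-w)a-wa^*=-w',\qquad\bar a'=-m\big[(1-w)a^2+wa^{*2}\big],\qquad a+a^*=\Theta'/\Theta,\tag{5.2}$$
$$I(j)=j\big(w(0)\beta_0-w(1)\beta_1\big)+\frac\kappa m\big(\bar a(1)T_1^m-\bar a(0)T_0^m\big).\tag{5.3}$$

*Proof.* The term $\int\chi\beta'^2$ is a multiple of $\int((\Theta^{m/2})')^2$. It bounds $\Theta$ from above, and for $j=0$ it is minimal when $\Theta^{m/2}$ is affine. The integrand in (5.1) is at least $2|j\beta'|$, which bounds $\beta$ from above when $j\ne0$. The direct method gives a minimizer, and the Euler–Lagrange equation shows that minimizers are smooth.

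The infimum of the integral in (5.1) is an infimum of increasing affine functions of $j^2$, so it is continuous. The integral is at least $cj^2$ if $\min\beta\ge\frac12(\beta_0\wedge\beta_1)$, and at least $2|j|(\beta_0\vee\beta_1)$ otherwise. Thus $I$ diverges at infinity. Finally, $I(j)=0$ means that $\kappa\Theta^m\Theta'=-j$ for some admissible $\Theta$, that is, $j=j_*$.

Let now $j\ge0$, and let $r_0$ be a point where $\beta$ is minimal. Put $\theta(r)=\int_{r_0}^rj/\chi$ and
$$P=\frac{\beta+\theta}2,\quad R=\frac{\beta-\theta}2,\qquad w=\frac R\beta,\quad a=-\frac{R'}\beta,\quad a^*=-\frac{P'}\beta .$$
The Euler–Lagrange equation is
$$(\chi\beta')'=\frac{m+2}{2\beta}\,\chi(\theta'^2-\beta'^2),\tag{5.4}$$
and it implies that $\chi(\theta'^2-\beta'^2)$ is constant. Together with $(\chi\theta')'=0$, it gives $\beta P''=(m+2)P'^2$ and $\beta R''=(m+2)R'^2$.

Since $\bar a=-(PR)'/\beta^2$, differentiation yields (5.2) and $\frac\kappa m(\bar a\beta^{-m})'=\chi P'R'$. As $j=\chi(P'-R')$, the right side of (5.3) equals
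$$\int_0^1(-jR'+\chi P'R')\,dr=\int_0^1\chi R'^2\,dr=I(j).$$

Since $w=\frac12(1-\theta/\beta)$, it remains to show that $|\theta|<\beta$ and that $\theta/\beta$ is nondecreasing. This is clear for $j=0$. For $j>0$ use $\theta$ as the variable, and denote its derivatives by dots. Then $\dot\beta=\chi\beta'/j$ and $\dot\beta^2=1-A\beta^{-m-2}$ for a constant $A$. By (5.4), $\ddot\beta$ has the sign of $A$. Monotonicity will follow from $\beta-\theta\dot\beta>0$.

If $A\le0$, then $|\dot\beta|\ge1$, so $|\theta|\le\beta-\beta(r_0)<\beta$. Concavity gives $\beta-\theta\dot\beta\ge\beta(r_0)>0$.

If $A=\beta_*^{m+2}>0$, then $\beta\ge\beta_*$, and $\beta$ is strictly monotone on each side of $r_0$. Since $m>0$,
$$|\theta|=\int_{\beta(r_0)}^\beta\frac{dy}{\sqrt{1-(\beta_*/y)^{m+2}}}\le\int_{\beta_*}^\beta\frac{dy}{\sqrt{1-(\beta_*/y)^2}}=\sqrt{\beta^2-\beta_*^2}<\beta .$$
As $|\dot\beta|<1$, we again have $\beta-\theta\dot\beta>0$. ∎

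### 5.2 The entropy current

Consider a balanced pair with current $j$. From now on constants do not depend on $N$. A star on a measure denotes its image under $(\zeta,\zeta')\mapsto(\zeta',\zeta)$.

Let $U_n$ be the union of the layers $0,\dots,n$. Let $p_n$ be the density of the marginal of $\mu$ on $U_n$. For $b\subset U_n$, let $Q_b^n,F_b^n$ be the marginals of $Q_b,F_b$ on $U_n$. Summing over the edges $b=(x_i,x_i+e)$, $e\in\{e_1,\dots,e_d\}$, define for $i<n$
$$h_i=\sum_bH(Q_b|F_b),\qquad h^*_{i,n}=\sum_bH\big((Q^n_b)^*|F^n_b\big),\qquad\bar h_i=h_i+h^*_{i,N}.$$
Taking marginals decreases $H$, so $h^*_{i,n}$ increases with $n$.

For $1\le n<N$ and $b=(x_n,x_{n+1})$, the *entropy current* is
$$S_n=Q_b(\Delta_n),\qquad\Delta_n=\nabla_b\log p_n .$$
We also set $S_N=\beta_1j/N$. The next lemma holds for an arbitrary density $p$. With (2.3), it shows that $(\Delta_n)_+$ is $Q_b$-integrable.

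**Lemma 5.2.** *There are $\gamma_0,C>0$, depending only on the exchange rule, such that $F_b\big(e^{\gamma_0(\Delta_n)_+}\big)\le C\mu(s_b^m)$.*

*Proof.* Let $\eta$ and $\eta'=vs_b$ be the energies at $x_n$ before and after the jump. Write $p_n(\eta)$ for $p_n$ with its other arguments fixed. We have $s_b^mv^{m+\alpha}dv=\eta'^{\,m+\alpha}s_b^{-\alpha-1}d\eta'$ and $s_b\ge\eta\vee\eta'$. Hence
$$s_b^m\int_0^1v^{m+\alpha}e^{\Delta_n}dv\le\int_0^\infty\frac{p_n(\eta')}{p_n(\eta)}\,\frac{\eta'^{\,m+\alpha}}{(\eta\vee\eta')^{\alpha+1}}\,d\eta'.$$
The right side depends only on the energies in $U_n$, so the factor $p_n(\eta)$ cancels when we integrate it against $\mu$. Since $\int_0^\infty\eta^{\alpha-1}(\eta\vee\eta')^{-\alpha-1}d\eta=(1+\alpha^{-1})/\eta'$, we obtain
$$\mu\Big(s_b^m\int_0^1v^{m+\alpha}e^{\Delta_n}dv\Big)\le(1+\alpha^{-1})\,\mu(\zeta_{x_n}^m).$$
By Young's inequality,
$$ke^{\gamma\Delta_n}\le k^q+v^{m+\alpha}e^{\Delta_n}+v^{-\gamma(m+\alpha)/(1-1/q-\gamma)} .$$
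The last term is integrable in $v$ when $\gamma$ is small. ∎

**Lemma 5.3** (Partial time reversal). *For $1\le n\le N$,*
$$\mathcal C\ \ge\ \frac{\beta_0j}N-S_n+\sum_{i<n}h^*_{i,n}+\sum_{i>n}h_i-\frac C{N^2}.\tag{5.5}$$

*Proof.* For $b\subset U_n$ we have $F_b^n=p_n\lambda K_b$, and $\lambda K_b$ is symmetric. Therefore
$$H\big((Q_b^n)^*|F_b^n\big)=H\big(Q_b^n|(F_b^n)^*\big)=H(Q_b^n|F_b^n)-Q_b(\nabla\log p_n).\tag{5.6}$$
The positive part of $\nabla\log p_n$ is $Q_b$-integrable, because $F_b(e^{\nabla\log p_n})\le F_b(1)$.

Let $n<N$. Up to a constant, $\log p_n=g-\beta_0\sum_{x\text{ in layer }0}\zeta_x$, where $g$ is as in condition 2. That condition gives
$$\sum_{b\subset U_n}Q_b(\nabla\log p_n)\ \ge\ N^{d-1}(\beta_0J_0-S_n)-\varrho .$$
For $n=N$ the same holds with $\beta_1J_1$ in place of $-S_n$.

Now sum (5.6) over $b\subset U_n$ and use $H(Q_b^n|F_b^n)\le H(Q_b|F_b)$. Add the costs of the remaining edges, and drop the nonnegative terms of the edges that start in layer $n$. Condition 3 gives (5.5). ∎

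Let $\phi$ be antisymmetric on an edge $b$ starting at $x_n$, and suppose $e^{\gamma\phi_+}$ is $F_b$-integrable. Then $Q_b(\phi)=(Q_b-F_b)(\phi_+)-(Q_b^*-F_b)(\phi_+)$. Apply (2.3) with $\gamma\phi_+$ to the first term and with $-\gamma\phi_+$ to the second. We get
$$Q_b(\phi)\le\gamma^{-1}\bar h_n+\gamma\,F_b\big(\phi_+^2e^{\gamma\phi_+}\big).\tag{5.7}$$
In particular, by Lemma 5.2,
$$S_n\le\gamma^{-1}\bar h_n+C\gamma\,\mu(s_b^m),\qquad0<\gamma\le\gamma_0/2,\quad n<N.\tag{5.8}$$

### 5.3 Proof of Proposition 2.4(a)

The functional $H$ dominates the squared Hellinger distance. So, for an edge starting in layer $n$,
$$D_b:=\int\lambda K_b\,(\nabla\sqrt p)^2=\int\big(\sqrt{dF_b}-\sqrt{dF_b^*}\big)^2\le2\bar h_n .$$

Let $\Lambda$ be a box all of whose edges belong to the graph, and put $D_\Lambda=\sum_{b\subset\Lambda}D_b$. Let $\tilde p$ be the $\lambda$-average of $p$ given $\Sigma_\Lambda$ and the energies outside $\Lambda$. The corresponding average of $(\sqrt p-\sqrt{\tilde p})^2$ is at most twice the conditional variance of $\sqrt p$. Thus (4.1) gives
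$$\int\Sigma_\Lambda^m\big(\sqrt p-\sqrt{\tilde p}\big)^2d\lambda\le C_\Lambda D_\Lambda .\tag{5.9}$$

From now on $z$ is a complex number with real part $m$. Let $f=\Sigma_\Lambda^z\hat f$, where $\hat f$ is a bounded function of degree zero of the energies in $\Lambda$, and suppose $\nu(f)=0$. The number $\nu(\Sigma_\Lambda^z)$ is a ratio of Gamma functions and does not vanish. Hence $\nu(\hat f)=0$ and $\int f\tilde p\,d\lambda=0$. Writing $p-\tilde p=2\sqrt{\tilde p}(\sqrt p-\sqrt{\tilde p})+(\sqrt p-\sqrt{\tilde p})^2$, we find
$$|\mu(f)|\le C_\Lambda\Big(\|\hat f\|_{L^2(\nu)}\sqrt{D_\Lambda\,\mu(\Sigma^m_\Lambda)}+\|\hat f\|_\infty D_\Lambda\Big).\tag{5.10}$$

Put $M_n^z=\mu(\zeta_{x_n}^z)/\nu(\xi_0^z)$ and $M_n=M_n^m$. Then $M^z_0=T_0^z$ and $M^z_N=T_1^z$. Apply (5.10) on one edge and use $D_b\le C\mu(s_b^m)$. This gives
$$|M^z_{n+1}-M^z_n|\le C_z\sqrt{\bar h_n(M_n+M_{n+1})},\qquad\big|\sqrt{M_{n+1}}-\sqrt{M_n}\big|\le C\sqrt{\bar h_n}.\tag{5.11}$$

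Reflecting the slab exchanges $T_0$ with $T_1$ and $j$ with $-j$, and preserves Definition 2.3 and formula (1.2). So if (a) fails we may assume $j=j_N\to+\infty$.

Inequality (5.5) with $n=N$ gives $\sum_n\bar h_n\le Cj/N$. Then $M_n\le C(1+nj/N)$ by (5.11). For $1\le n<N$, (5.5) and (5.8) give
$$\frac{\beta_0j}{2N}\le S_n\le\frac{\bar h_n}\gamma+C\gamma\,\frac jN\Big(n+\frac Nj\Big).$$
Choose $\gamma=c/(n+N/j)$ with $c$ small. We get $\bar h_n\ge c'(j/N)(n+N/j)^{-1}$. Summing over $n$ shows that $\sum_{n=1}^{N-1}(n+N/j)^{-1}$ is bounded. This is false when $N$ and $j$ both diverge. ∎

### 5.4 The limiting forms

By part (a) and (5.5), $\sum_n\bar h_n\le C/N$. By (5.11) the $M_n$ are bounded. By (5.5), and (5.8) with $\gamma=1/N$, also $\sum_n|S_n|\le C$.

Limits in $N$ are now taken along an arbitrary free ultrafilter, which suffices for (b) and (c). By (5.11), $M^z_{\lfloor rN\rfloor}$ converges uniformly to a continuous function $M^z(r)$ with boundary values $T_0^z,T_1^z$. We write $M=M^m$. For $g\in C^1$ we set $\int g\,dM^z=[gM^z]_0^1-\int g'M^z\,dr$.

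Let $f$ be local of degree $z$, with $|f|\le C\Sigma_\Lambda^m$. Applying (5.10) to $f-\nu(f)\xi_0^z/\nu(\xi_0^z)$ gives
$$\mu(\tau_{x_n}f)=M^z(n/N)\,\nu(f)+o(1),\tag{5.12}$$
uniformly in $n$. Here and below, $n$ is restricted so that the translated functions depend on internal energies only.

For a bounded local form $\phi$, let $Q_n(\phi)$ and $F_n(\phi)$ be the integrals of $\tau_{x_n}\phi$, summed over the $d$ edges starting at $x_n$. If $\phi$ is a test form, (5.12) gives
$$\tfrac12F_n(\phi^2)=M(n/N)\|\phi\|^2+o(1).$$
Use $|F_n(\phi)|^2\le C\bar h_nF_n(\phi^2)$, and (5.7) for $\pm\phi$ with $\gamma=1/(N\|\phi\|)$. It follows that
$$\lim_N\sum_n\big(|F_n(\phi)|+|Q_n(\phi)|\big)\le C\|\phi\|.\tag{5.13}$$
So for each $g\in C[0,1]$ there are $\omega^Q_g,\omega_g^F\in\mathcal H$ such that, for all test forms,
$$\langle\omega_g^Q,\phi\rangle=\lim_N\sum_ng(\tfrac nN)Q_n(\phi),\qquad\langle\omega_g^F,\phi\rangle=-\lim_N\sum_ng(\tfrac nN)F_n(\phi).$$
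By (5.13), a bounded shift of $n$ in the argument of $g$ does not affect these limits.

**Lemma 5.4.** *We have $\omega_g^Q\perp\mathcal H_0$. For $g\in C^1$, $\langle\omega_g^F,\omega_*\rangle=\frac\kappa m\int g\,dM$.*

*Proof.* Let $G$ be bounded, local and of degree zero. Apply condition 1 to $\tau_{x_n}G$, multiply by $g(n/N)$ and sum over $n$. By invariance under the translations of the torus, the limit is $\langle\omega_g^Q,dG\rangle=0$. Lemma 4.1 gives the first assertion.

Next we show that $\omega_g^F$ is closed. Fix $\Lambda=\Lambda_\ell$. On functions $f=\Sigma_\Lambda^m\hat f$ as in (5.10), the functional $\lim_N\sum_ng(n/N)\mu(\tau_{x_n}f)$ is bounded by $C_\ell\|\hat f\|_{L^2(\nu)}$. It therefore equals $\nu(G_\ell f)$ for some function $G_\ell\in L^2(\nu)$ of $\xi_\Lambda$, of degree zero.

Take an edge $b\subset\Lambda$ and a bounded antisymmetric $\phi$ on $b$, of degree zero and depending only on $\Lambda$. The choice $f=-\int K_b\,\phi$ gives
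$$\langle\omega_g^F,[\phi]\rangle=\langle[\nabla_bG_\ell],[\phi]\rangle .$$
So $[\nabla_bG_\ell]$ is the orthogonal projection of $\omega_g^F$ on the closed span of these $[\phi]$. Its norm is at most $\|\omega_g^F\|$. By Lemma 4.1 it tends to the corresponding component of $\omega_g^F$ as the distance from $b$ to $\Lambda^c$ grows. Thus $\omega_g^F$ is closed.

For $f=\xi^m$, $\psi_f$ is a test form and $-F_n(\psi_f)=\nu(\xi_0^m)(M_{n+1}-M_n)$. Summation by parts gives $\langle\omega_g^F,\psi_f\rangle=\nu(\xi_0^m)\int g\,dM$. Now use (4.4). ∎

The next proof shows what remains of the hidden temperature of [7]. Given the other energies in $U_n$, the energy at $x_n$ is nearly Gamma distributed, at a temperature that can be read from its neighbors.

**Lemma 5.5.** *If $g\ge0$, then $\lim_N\sum_{n=1}^{N-1}g(n/N)S_n\le\langle\omega_g^Q,\omega_*\rangle$.*

*Proof.* Fix $\ell$. By (5.8) with $\gamma=N^{-1/2}$, the indices within distance $\ell$ of $0$ or $N$ can be ignored. For the other indices put
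$$\hat T=\frac{\zeta_{x_{n-\ell}}+\dots+\zeta_{x_{n-1}}}{\alpha\ell},\qquad\hat p_n=p_n^-\,\frac{e^{-\zeta_{x_n}/\hat T}}{\Gamma(\alpha)\hat T^\alpha},$$
where $p_n^-$ is the density of the marginal on $U_n\setminus\{x_n\}$. Call a quantity *negligible* if its supremum over $n$ vanishes as $N\to\infty$ and then $\ell\to\infty$.

We claim that $\int\hat T^m|p_n-\hat p_n|\,d\lambda$ is negligible. Let $\Lambda$ be the segment from $x_{n-\ell}$ to $x_{n+\ell}$. By (5.9), replacing $p$ by $\tilde p$ changes the integral by $o(1)$.

Under $\tilde p$, condition on $Z=\zeta_{x_n}+\dots+\zeta_{x_{n+\ell}}$ and on all the energies that do not appear in this sum. Then $\zeta_{x_n}/Z$ is Beta$(\alpha,\alpha\ell)$. The $L^1$ distance between this conditional law of $\zeta_{x_n}$ and the Gamma law of scale $\hat T$ is a function $\epsilon_\ell(Z/\hat T)\le2$. By convexity and (5.12), the integral is at most
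$$\frac{\mu(\Sigma_\Lambda^m)}{\nu(\Sigma_\Lambda^m)}\,\nu\big(\hat T^m\epsilon_\ell(Z/\hat T)\big)\le C\,\nu\big(\hat T^m\epsilon_\ell(Z/\hat T)\big)+o(1).$$
This vanishes as $\ell\to\infty$, by the law of large numbers and Scheffé's lemma. The claim follows.

Let $b=(x_n,x_{n+1})$ and fix $\delta>0$. Let $\mathcal B$ be the set where $|\log(p_n/\hat p_n)|\le\delta$ fails. By the claim, $\mu(\hat T^m\mathbf 1_{\mathcal B})$ is negligible. For any $K$,
$$F_b(\zeta\in\mathcal B)\le CK^m\mu(\hat T^m\mathbf 1_{\mathcal B})+C\mu\big(s_b^m\mathbf 1\{s_b>K\hat T\}\big).$$
By (5.12) the last term is small in the iterated limit when $K$ is large. So $F_b(\zeta\in\mathcal B)$ is negligible, and so is $F_b(s_b>\ell\hat T)$. The same holds for $F_b(\zeta'\in\mathcal B)$, which is at most $2F_b(\zeta\in\mathcal B)+2D_b$.

Let $\phi_\ell$ be $(\zeta_{x_n}-\zeta'_{x_n})/\hat T$, truncated at $\pm\ell$. Outside the three events above, $|\Delta_n-\phi_\ell|\le2\delta$. By (5.12), $F_b(\phi_\ell^8)$ stays bounded in the iterated limit. Take $\gamma=K/N$. Lemma 5.2 and the Cauchy–Schwarz inequality now show that $F_b\big((\Delta_n-\phi_\ell)_+^2e^{\gamma(\Delta_n-\phi_\ell)_+}\big)$ is negligible. Applying (5.7) to $\Delta_n-\phi_\ell$, we get
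$$\limsup_{\ell\to\infty}\lim_N\sum_ng(\tfrac nN)\big(S_n-Q_b(\phi_\ell)\big)\le C/K .$$

Translated to the origin, the $\phi_\ell$ are test forms converging to $E_1$ in $\mathcal H$. Let $K\to\infty$. The resulting bound is $\langle\omega_g^Q,E_1\rangle$, which equals $\langle\omega_g^Q,\omega_*\rangle$ by Lemma 5.4. ∎

### 5.5 Proof of Proposition 2.4(b),(c)

By reflection we may assume $j\ge0$. Take $w,a,a^*$ from Lemma 5.1 and write $w_n=w(n/N)$. Let $\phi$ be a test form depending on $\Lambda_\ell$, $\ell\ge1$.

Average the inequalities (5.5), giving weight $w_{n-1}-w_n$ to each $n<N$ and weight $w_{N-1}$ to $n=N$. Give the remaining weight $1-w_0$ to the inequality $\mathcal C\ge\sum_ih_i$. Since $h^*_{i,n}\ge h^*_{i,i+\ell}$ for $n\ge i+\ell$, we obtain
$$N\mathcal C\ge j\big(w(0)\beta_0-w(1)\beta_1\big)+\sum_{n<N}w'(\tfrac nN)S_n+N\sum_{\ell<i<N-\ell}\big[(1-w_i)h_i+w_ih^*_{i,i+\ell}\big]-o(1).\tag{5.14}$$
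Shifting the weights costs $o(1)$, because $\sum\bar h_i\le C/N$ and $\sum|S_n|\le C$.

For bounded forms $\varphi,\varphi^*$ depending on $\Lambda_\ell$, use (2.3) with $\varphi/N$ and $\varphi^*/N$:
$$\begin{aligned}Nh_i&\ge Q_i(\varphi)-F_i(\varphi)-\tfrac1{2N}F_i(\varphi^2)-O(N^{-2}),\\ Nh^*_{i,i+\ell}&\ge-Q_i(\varphi^*)-F_i(\varphi^*)-\tfrac1{2N}F_i(\varphi^{*2})-O(N^{-2}).\end{aligned}$$

Let $\psi=\psi_{\xi^z}/\nu(\xi_0^z)$. Then $-F_i(\psi)=M^z_{i+1}-M^z_i$ and $\langle\omega_*,\psi\rangle=z$. For a complex valued $g\in C^1[0,1]$, choose
$$\varphi=a\phi+\frac{\operatorname{Re}(g\psi)}{1-w},\qquad\varphi^*=a^*\phi+\frac{\operatorname{Re}(g\psi)}w,$$
with all coefficients evaluated at $i/N$. The terms $Q_i(\psi)$ cancel in (5.14). By (5.2), (5.12) and Lemma 5.5 applied to $-w'\ge0$,
$$\begin{aligned}\lim N\mathcal C\ge{}&j\big(w(0)\beta_0-w(1)\beta_1\big)+\langle\omega^Q_{-w'},\phi-\omega_*\rangle+\langle\omega^F_{\bar a},\phi\rangle+\frac{\|\phi\|^2}m\int\bar a'M\,dr\\&+2\operatorname{Re}\Big\{\int g\,dM^z-\langle\phi,\psi\rangle\int g\,\frac{\Theta'}\Theta M^z\,dr\Big\}-C_z\|g\|_\infty^2 .\end{aligned}$$

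The constant $C_z$ does not depend on $\phi$, so we may let $\phi\to\omega_*$. The second term vanishes. By Lemma 5.4 the third and fourth add up to $\frac\kappa m[\bar aM]_0^1$. Then (5.3) gives
$$\lim N\mathcal C\ge I(j)+2\operatorname{Re}\Big\{\int g\,dM^z-z\int g\,\frac{\Theta'}\Theta M^z\,dr\Big\}-C_z\|g\|_\infty^2 .$$
The choice $g=0$ proves (b).

If $N\mathcal C\to I(j)$, replace $g$ by small complex multiples of itself. The expression in braces must vanish for every $g$. Hence $(M^z)'=z(\Theta'/\Theta)M^z$, and so $M^z=\Theta^z$.

Apply (5.12) to $f=\Sigma_\Lambda^m\prod_{y\in\Lambda}\zeta_y^{\,it_y}$ with real $t_y$. It gives $\mu(\tau_{x_{\lfloor rN\rfloor}}f)\to\nu_{\Theta(r)}(f)$. By Lévy's theorem in logarithmic coordinates, the marginals of $\mu$ around $x_{\lfloor rN\rfloor}$, weighted by $\Sigma_\Lambda^m$, converge weakly to $\Sigma_\Lambda^m\nu_{\Theta(r)}$. So the unweighted marginals converge vaguely on $(0,\infty)^\Lambda$ to the probability $\nu_{\Theta(r)}$, and hence weakly. This proves (c). ∎

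## 6 Energy packets

In this section we prove Proposition 2.5. The flow must be exactly stationary, although the temperature varies. We obtain it by carrying a packet of energy from one reservoir to the other.

**The measure.** Let $\Theta$ be a minimizer for $j$, with $\beta$ and $\chi$ as in (5.1), and fix $\delta>0$. By Lemma 4.1 there is a bounded local $G$ of degree zero with $\|E_1+dG\|^2\le(1+\delta)\kappa$. Let $r_x$ be the first coordinate of $x$ divided by $N$, and define
$$p\propto\exp\Big\{-\sum_{x\in\overline{\mathbb V}}\beta(r_x)\zeta_x-\frac1N\sum_x\frac{\beta'}\beta(r_x)\,\tau_xG\Big\}.$$
The second sum is over the $x$ for which $\tau_xG$ depends only on internal energies. Thus $\mu=\bar\mu\otimes\nu_\partial$.

Consider a fixed box near $x$, and condition on the energies outside it. The density of $\mu$ with respect to $\nu_{\Theta(r_x)}$ in the box is then $e^{O((1+\Sigma)/N)}$, where $\Sigma$ is the energy in the box. On every edge $\nabla\log p=O((1+s_b)/N)$. On the edges starting at $x$, away from the boundary,
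$$\nabla\log p=-\frac1N\,\frac{\beta'}\beta(r_x)\,\tau_x\big(\beta(r_x)E_1+dG\big)+O\Big(\frac{1+s_b}{N^2}\Big).$$
Since $D_b=F_b\big((e^{\nabla\log p/2}-1)^2\big)$, dominated convergence gives
$$\limsup_NN^{2-d}\,\frac12\sum_bD_b\le\frac{1+\delta}4\int_0^1\chi\beta'^2\,dr.\tag{6.1}$$
Let $\bar F_b=\sqrt{p(\zeta)p(\zeta')}\,\lambda K_b$. It is symmetric, and $F_b(1)-\bar F_b(1)=D_b/2$.

**Moving a packet across a cube.** Let $Y$ be uniform on $[1,2]$ and independent of $\zeta\sim\mu$, and put $\bar Y=\mathbb EY$. Let $\rho_x$ be the density, with respect to $\mu$, of the configuration obtained by adding $Y$ to the energy at $x$. Explicitly,
$$\rho_x(\zeta)=\int_1^2\mathbf 1_{\{y<\zeta_x\}}\Big(1-\frac y{\zeta_x}\Big)^{\alpha-1}e^{y\beta(r_x)+O(1/N)}\,dy .$$
This function is bounded and vanishes for $\zeta_x<1$.

For a box $\Lambda$, put $\sigma_\Lambda=\sum(\rho_{x+e_1}-\rho_x)$, the sum being over the edges $(x,x+e_1)\subset\Lambda$. Moving the packet inside $\Lambda$ changes neither $\Sigma_\Lambda$ nor the outside energies. So $\sigma_\Lambda$ has conditional mean zero on each fibre where these are fixed. Define
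$$\mathcal R_\Lambda=\sup_{g\text{ bounded}}\Big\{2\mu(\sigma_\Lambda g)-\sum_{b\subset\Lambda}\bar F_b\big((\nabla g)^2\big)\Big\}.$$
Let $\mathcal R_\ell(T)$ be the same quantity for the cube $\Lambda_\ell$, with $\mu$ replaced by $\nu_T$.

The supremum decomposes over the fibres, and only those with $\Sigma_\Lambda\ge1$ contribute. On such a fibre, the supremum is the squared norm of $\sigma_\Lambda\mu$ in the dual of the Dirichlet form. By (4.1), the equilibrium dual norm of a signed measure of total mass zero is at most $C_\Lambda$ times the supremum of its density. The conditional measure and the conductances $\bar F_b$ differ from the equilibrium ones by factors $e^{O((1+\Sigma_\Lambda)/N)}$, and $\sigma_\Lambda$ differs from its equilibrium version by $O(1/N)$. Integrating over the fibres gives, uniformly,
$$\mathcal R_{x+\Lambda_\ell}=\mathcal R_\ell(\Theta(r_x))+O(1/N),\qquad\mathcal R_b\le C\quad\text{for each edge }b=(x,x+e_1).\tag{6.2}$$
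The same comparison shows that $\mathcal R_\ell$ is continuous in $T$.

Let $f_T$ be the density of the law of $\xi_0+Y/T$ with respect to that of $\xi_0$ under $\nu$. Then $\operatorname{Cov}_\nu(f_T(\xi_0),\xi_0)=\bar Y/T$. By scaling,
$$2T^m\mathcal R_\ell(T)=\sup_g\sum_{b\subset\Lambda_\ell}\Big(2\langle[\nabla_bg],\psi_{f_T}\rangle-\|\nabla_bg\|^2\Big)\le|\Lambda_\ell|\,\|\psi_{f_T}\|^2 .$$
Approximate maximizers satisfy the bound in (4.3). Let $\omega$ be a weak limit point of their averaged gradients, and put $y=\langle\omega,\omega_*\rangle/\kappa$. By convexity and (4.4), along the corresponding sequence,
$$\limsup_\ell\frac{2T^m\mathcal R_\ell(T)}{|\Lambda_\ell|}\le2\langle\omega,\psi_{f_T}\rangle-\|\omega\|^2\le\frac{2y\bar Y}T-\kappa y^2\le\frac{\bar Y^2}{\kappa T^2}.$$
The norms $\|\psi_{f_T}\|$ are bounded on compact sets of temperatures. So we can fix $\ell$ such that, with $A=2\ell(2\ell+1)^{d-1}$,
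$$\frac1A\int_0^1\mathcal R_\ell(\Theta(r))\,dr\le(1+\delta)\int_0^1\frac{\bar Y^2}{2\chi}\,dr.\tag{6.3}$$

**The flow.** By the Riesz theorem there are antisymmetric functions $\psi^\Lambda_b$, $b\subset\Lambda$, such that for all bounded $g$,
$$\sum_{b\subset\Lambda}\bar F_b(\psi_b^\Lambda\nabla g)=\mu(\sigma_\Lambda g),\qquad\sum_{b\subset\Lambda}\bar F_b\big((\psi^\Lambda_b)^2\big)=\mathcal R_\Lambda .$$

Consider the translates $\Lambda\subset\mathbb V$ of $\Lambda_\ell$. Each edge lies in at most $A$ of them, and in exactly $A$ if it is far from the boundary. For $b=(x,x+e_1)$ let $c_b=1-A^{-1}\#\{\Lambda:b\subset\Lambda\}$, and put
$$\Psi=\frac j{N\bar Y}\Big(\frac1A\sum_\Lambda\psi^\Lambda+\sum_bc_b\,\psi^b\Big).$$
Only $O(N^{d-1})$ of the $c_b$ are nonzero. By the Cauchy–Schwarz inequality, (6.2) and (6.3),
$$\limsup_NN^{2-d}\,\frac12\sum_b\bar F_b(\Psi_b^2)\le\frac{1+\delta}4\int_0^1\frac{j^2}\chi\,dr.\tag{6.4}$$

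The sources telescope, and so
$$\sum_b\bar F_b(\Psi_b\nabla g)=\frac j{N\bar Y}\Big(\sum_{x\text{ in layer }N}\mu(\rho_xg)-\sum_{x\text{ in layer }0}\mu(\rho_xg)\Big).\tag{6.5}$$
By truncation this extends to functions $g$ bounded by $C(1+\Sigma_{\overline{\mathbb V}})$ whose gradients are $O(1+s_b)$. Since $\mu=\bar\mu\otimes\nu_\partial$, the right side has the following values:

- it is $0$ if $g$ depends only on the internal energies;
- it is $-jN^{d-2}$ if $g$ is the energy of layer $0$;
- it is $-j(\beta_1-\beta_0)N^{d-2}$ if $g=\log p$.

Finally define $Q_b=\big(\sqrt{1+\Psi_b^2}+\Psi_b\big)\bar F_b$. Its density is positive, and $Q_b(\nabla g)=\bar F_b(\Psi_b\nabla g)$. So the first two assertions of Proposition 2.5 hold.

Since $\log(dQ_b/dF_b)=\operatorname{arsinh}\Psi_b+\frac12\nabla\log p$, we have
$$H(Q_b|F_b)=\bar F_b\Big(\Psi_b\operatorname{arsinh}\Psi_b-\sqrt{1+\Psi_b^2}+1\Big)+\frac12D_b+\frac12\bar F_b(\Psi_b\nabla\log p).$$
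The first integrand is at most $\Psi_b^2/2$. Sum over $b$ and use (6.1), (6.4) and (6.5):
$$\limsup_NN^{2-d}\sum_bH(Q_b|F_b)\le\frac{1+\delta}4\int_0^1\Big(\frac{j^2}\chi+\chi\beta'^2\Big)dr-\frac j2(\beta_1-\beta_0).$$
By (5.1) this is smaller than $I(j)+\varepsilon$ when $\delta$ is small. ∎
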